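\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Diffusion semigroups on $K$-convex spaces]
{Is every symmetric diffusion semigroup analytic on a $K$-convex space?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Pisier asserts that every symmetric diffusion semigroup is analytic on $L^p(\Omega;X)$, $1<p<\infty$, whenever the Banach space $X$ is $K$-convex. We disprove it.
For every $q>2$ we construct a reflexive space $X$ of type $2$ and cotype $q$ and a symmetric convolution semigroup $(T_t)$ on a compact group $G$ such that $\|T_t-T_s\|=2$ on $L^p(G;X)$ for all $t\neq s$.
The condition $q>2$ is sharp.
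The main tool is a spectral radius criterion for the type and cotype of a sum of normed spaces, which we apply to functions on cubic graphs of large girth.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Symmetric diffusion semigroups}
Let $\Omega$ be a probability space.
A \emph{symmetric diffusion semigroup}, in the sense of Stein \cite{Stein70}, is a strongly continuous semigroup $(T_t)_{t\geqslant0}$ of selfadjoint, positivity preserving operators on $L^2(\Omega)$ with $T_t1=1$.
For every Banach space $X$ and every $p\in[1,\infty)$ the operator $T_t\otimes I_X$ extends to a contraction $T_t^X$ of $L^p(\Omega;X)$.

We call the semigroup \emph{analytic on} $L^p(\Omega;X)$ if $t\mapsto T_t^X$ extends to a holomorphic operator-valued function on some sector $\{z\neq0\mid|\arg z|<\vartheta\}$.
One often requires the extension to be bounded as well.
We do not, and this only strengthens a counterexample.

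\subsection{$K$-convex spaces}
Let $\varepsilon_1,\varepsilon_2,\dots$ be independent uniform random signs.
A Banach space $X$ has \emph{type} $r\in(1,2]$, respectively \emph{cotype} $q\in[2,\infty)$, if for some constant $C$ and all finite families $(x_k)$ in $X$
$$
\Big(\mathbb E\Big\|\sum_k\varepsilon_kx_k\Big\|^2\Big)^{1/2}\leqslant C\Big(\sum_k\|x_k\|^r\Big)^{1/r},
$$
respectively
$$
\Big(\sum_k\|x_k\|^q\Big)^{1/q}\leqslant C\Big(\mathbb E\Big\|\sum_k\varepsilon_kx_k\Big\|^2\Big)^{1/2}.
$$
It is \emph{$K$-convex} if the natural projection of $L^2(X)$ onto the closed sum of the subspaces $\varepsilon_kX$ is bounded.
Pisier \cite{Pisier82} proved that $X$ is $K$-convex if and only if it has type $r$ for some $r>1$.
He deduced this from the analyticity of certain diffusion semigroups on $L^2(\Omega;X)$, and his work \cite{Pisier81,Pisier82} left the general case open.

\medskip\noindent\textbf{Question 1:}
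\begin{center}
\textit{If $X$ is $K$-convex and $1<p<\infty$, is every symmetric diffusion semigroup analytic on $L^p(\Omega;X)$?}
\end{center}

The affirmative statement is known as Pisier's conjecture; see \cite{Arhancet15,Xu15}.

\subsection{}
Should the answer be negative, one could still hope to rescue the statement for spaces that are closer to Hilbert space.

\medskip\noindent\textbf{Question 2:}
\begin{center}
\textit{Is it enough that $X$ has type $2$ and cotype $q$, with $q>2$ sufficiently close to $2$?}
\end{center}

\subsection{}
Pisier's argument works with commuting conditional expectations.
The simplest noncommuting situation is the method of alternating projections.

\medskip\noindent\textbf{Question 3:}
\begin{center}
\textit{If $X$ is $K$-convex, $1<p<\infty$ and $P_1,P_2$ are conditional expectations, does $\|(P_1P_2)^{N+1}-(P_1P_2)^N\|$ tend to $0$ on $L^p(\Omega;X)$?}
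\end{center}

\subsection{}
We answer all three questions in the negative.
Section~\ref{s:main} reviews earlier work and states the answers (Theorems~\ref{Th:main} and~\ref{Th:two}).
Section~\ref{s:sums} gives a criterion for a sum of normed spaces to have type $2$ and cotype $q$ (Theorem~\ref{Th:sum}).
It resembles the method by which Feshchenko \cite{Feshchenko} studies sums of complemented subspaces: estimates for pairs of summands are collected in a nonnegative matrix, and the summands are weighted so that only the spectral radius of this matrix matters.
In Section~\ref{s:graphs} the criterion is applied to functions on a graph of large girth (Theorem~\ref{Th:graph}).
The semigroup is constructed in Section~\ref{s:semigroup}.

\subsection{Notation}
All vector spaces are complex.
For a scalar function $F$ on a finite or countable set, $\|F\|_q$ is its $\ell^q$ norm with respect to counting measure.
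The indicator of a set $C$ is $1_C$.
We write $r(E)$ for the spectral radius of a matrix $E$ and $E^t$ for its transpose.
Inequalities between real vectors are understood coordinatewise.

\section{On analyticity of vector-valued semigroups}\label{s:main}

\subsection{Simple observations}\label{ss:obs}
Let $(T_t)$ be a strongly continuous semigroup of contractions on a Banach space, with generator $L$.

(1) If the semigroup is analytic, then $t\mapsto T_t$ is norm continuous on $(0,\infty)$.

(2) Suppose that for every $\zeta$ with $\operatorname{Re}\zeta<0$ there are unit vectors $f_n$ in the domain of $L$ with $\|Lf_n-\zeta f_n\|\to0$.
Then $\|T_t-T_s\|=2$ for all $t>s\geqslant0$, and the spectrum of $T_t$ is the closed unit disc for all $t>0$.

Indeed,
$$
\|T_tf_n-e^{t\zeta}f_n\|=\Big\|\int_0^te^{(t-\tau)\zeta}T_\tau(Lf_n-\zeta f_n)\,d\tau\Big\|\leqslant t\|Lf_n-\zeta f_n\|\to0.
$$
So the numbers $e^{t\zeta}$, which fill the punctured open disc when $t>0$, are approximate eigenvalues of $T_t$.
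Also $\|T_t-T_s\|\geqslant|e^{t\zeta}-e^{s\zeta}|$, and the right-hand side tends to $2$ as $\zeta\to\pi i/(t-s)$.

\subsection{Known results}\label{ss:known}
Let $1<p<\infty$. Analyticity on $L^p(\Omega;X)$ is known in the following cases.
\begin{enumerate}
\item (Stein, 1970, \cite[Chapter III]{Stein70})
$X=\mathbb C$, and the symmetric diffusion semigroup is arbitrary.
\item (Pisier, 1982, \cite{Pisier82})
$X$ is $K$-convex, and the semigroup is given by convolution with symmetric probability measures on a compact \emph{abelian} group.
Here $K$-convexity is also necessary.
\item (\cite[Remark 1.8]{Pisier82}, see also \cite{Xu20})
$X$ is superreflexive, that is, isomorphic to a uniformly convex space, and the symmetric diffusion semigroup is arbitrary.
\item (Arhancet, 2015, \cite{Arhancet15})
$X$ belongs to a certain large class of $K$-convex spaces, and the semigroup consists of selfadjoint contractive Fourier multipliers on a compact abelian group.
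Positivity is not needed, and there are noncommutative analogues.
\end{enumerate}
For uniformly convex $X$ the answer to Question 3 is positive; see Badea and Lyubich \cite{BL10}.

In view of (3), the three questions concern $K$-convex spaces that are not superreflexive.
Such spaces exist.
James \cite{James78} constructed a nonreflexive space of type $2$, and Pisier and Xu \cite{PX87} obtained, for each $q>2$, a nonreflexive space of type $2$ and cotype $q$.
We are not aware of an earlier answer to any of the three questions.

\subsection{Our results}

\begin{theorem}\label{Th:main}
Let $2<q<\infty$.
There exist a separable reflexive Banach space $X$ of type $2$ and cotype $q$, a compact metrizable group $G$, and a symmetric diffusion semigroup $(T_t)$ on $G$, given by convolution with symmetric probability measures, with the following properties.
For every $p\in[1,\infty)$, on the space $L^p(G;X)$,
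\begin{enumerate}
\item $\|T_t^X-T_s^X\|=2$ for all $t>s\geqslant0$;
\item the spectrum of $T_t^X$ is the closed unit disc for every $t>0$.
\end{enumerate}
In particular, $X$ is $K$-convex and $(T_t)$ is not analytic on $L^p(G;X)$ for any $p$.
\end{theorem}

Thus Pisier's theorem on convolution semigroups does not extend to nonabelian compact groups.

\begin{theorem}\label{Th:two}
Let $X$ be the space constructed for Theorem~\ref{Th:main}.
There exist a probability space $\Omega$ and conditional expectations $P_1,P_2$ on it such that
$$\|(P_1P_2)^{N+1}-(P_1P_2)^N\|=2\quad\text{on }L^p(\Omega;X)$$
for all $N\geqslant1$ and all $p\in[1,\infty)$.
\end{theorem}

\subsection{On the necessity of the condition $q>2$}
A space of type $2$ and cotype $2$ is isomorphic to a Hilbert space, by Kwapie\'n's theorem \cite{Kwapien72}.
Hence result (3) of Subsection~\ref{ss:known} shows that Theorem~\ref{Th:main} fails for $q=2$.
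The same result shows that ``reflexive'' cannot be replaced by ``superreflexive''.

We do not decide whether \emph{every} space that is not superreflexive admits a nonanalytic symmetric diffusion semigroup.
For nontrivial Markov type, another property defined through reversible Markov chains, equivalence with superreflexivity is the main result of the recent preprint \cite{OpenAI26}.

\section{Sums of normed spaces}\label{s:sums}

From now on $q\in(2,\infty)$ is fixed.

\subsection{Definitions}\label{ss:kappa}
It is convenient to treat type and cotype together.
Call a finite scalar matrix $A=(a_{hk})$ \emph{admissible} if it has norm at most $1$ as an operator from $\ell^2$ to $\ell^q$.
For a normed space $Y$ let $\kappa_q(Y)$ be the least $\kappa\in[0,\infty]$ such that
$$
\Big(\sum_h\Big\|\sum_ka_{hk}x_k\Big\|^q\Big)^{1/q}\leqslant\kappa\Big(\sum_k\|x_k\|^2\Big)^{1/2}
$$
for all admissible $A$ and all $x_k\in Y$.
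We shall use Minkowski's inequality in the form
\begin{equation}\label{eq:Mink}
\Big(\sum_h\Big(\sum_i|t_{hi}|^2\Big)^{q/2}\Big)^{2/q}\leqslant\sum_i\Big(\sum_h|t_{hi}|^q\Big)^{2/q}.
\end{equation}
The constant $\kappa_q$ has three elementary properties.

(a) If $\kappa_q(Y)<\infty$, then $Y$ has type $2$ and cotype $q$.
To see this, let $x_1,\dots,x_m\in Y$ and let $\varepsilon$ run over $\{-1,1\}^m$.
By Khintchine's inequality, the matrix $a_{\varepsilon k}=2^{-m/q}\varepsilon_k$ is admissible after division by a constant depending only on $q$. This gives type $2$.
The matrix $a_{k\varepsilon}=2^{-m/2}\varepsilon_k$ has orthonormal rows, so it is admissible.
It maps the family $(2^{-m/2}\sum_k\varepsilon_kx_k)_\varepsilon$ to the family $(x_k)_k$. This gives cotype $q$.

(b) If $Y$ is the $\ell^2$-sum of spaces $Y_n$, then $\kappa_q(Y)\leqslant\sup_n\kappa_q(Y_n)$, by \eqref{eq:Mink}.

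(c) If $A$ is admissible and $F_k$ are scalar functions on a set, then
\begin{equation}\label{eq:lq}
\sum_h\Big\|\sum_ka_{hk}F_k\Big\|_q^q\leqslant\sum_y\Big(\sum_k|F_k(y)|^2\Big)^{q/2}\leqslant\Big(\sum_k\|F_k\|_q^2\Big)^{q/2}.
\end{equation}
The first inequality is admissibility at each point $y$, and the second is \eqref{eq:Mink}.

\subsection{A spectral radius criterion}
Let $Y$ be a finite dimensional vector space with norms $\|\cdot\|_{(0)},\dots,\|\cdot\|_{(J)}$, and put $Y_j=(Y,\|\cdot\|_{(j)})$.
Given positive weights $w_0,\dots,w_J$, equip $Y_0\times\dots\times Y_J$ with the weighted $\ell^2$ norm.
The sum operator $(x_0,\dots,x_J)\mapsto x_0+\dots+x_J$ induces on $Y$ the quotient norm
$$
\|x\|_w=\min\Big\{\Big(\sum_{j=0}^Jw_j^2\|x_j\|_{(j)}^2\Big)^{1/2}\ \Big|\ x=x_0+\dots+x_J\Big\}.
$$

Let $E=(e_{ij})_{i,j=0}^J$ be a nonnegative matrix.
We say that $E$ \emph{controls} the norms $\|\cdot\|_{(j)}$ if, for every $j$, every admissible $A$ and all $x_k\in Y$, there are vectors $y_{hi}\in Y$ such that
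\begin{equation}\label{eq:control}
\sum_ka_{hk}x_k=\sum_{i=0}^Jy_{hi},\qquad
\Big(\sum_h\|y_{hi}\|_{(i)}^q\Big)^{1/q}\leqslant e_{ij}\Big(\sum_k\|x_k\|_{(j)}^2\Big)^{1/2}
\end{equation}
for all $h$ and all $i$, respectively.
So $\kappa_q(Y_j)$ may be large, provided that linear combinations of vectors from $Y_j$ can be shared out among all the summands.

\begin{theorem}\label{Th:sum}
Suppose that $E$ controls the norms $\|\cdot\|_{(j)}$.
Let $u,v$ be vectors with positive coordinates such that $Eu\leqslant\alpha u$ and $E^tv\leqslant\alpha v$, and put $w_j=(v_j/u_j)^{1/2}$.
Then $\kappa_q(Y,\|\cdot\|_w)\leqslant\alpha$.
\end{theorem}

\begin{remark}
Such vectors exist for every $\alpha>r(E)$: apply the Neumann series of $E/\alpha$ and of $E^t/\alpha$ to $(1,\dots,1)^t$.
The plan of lifting a problem through the sum operator, dominating the lifted map blockwise by $E$, and taking the weights from positive subinvariant vectors of $E$ resembles that of \cite[Theorems 2.1 and 2.2]{Feshchenko}.
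There the lifted map is linear, and one needs $r(E)<1$.
Here it need not be linear, and we need a bound for $r(E)$ that is independent of $J$.
Norms of the form $\|\cdot\|_w$ go back to the real interpolation method \cite{LP64}.
\end{remark}

\subsection{Proof of Theorem~\ref{Th:sum}}
Let $A$ be admissible and $x_k\in Y$.
Choose decompositions $x_k=\sum_jx_{kj}$ attaining $\|x_k\|_w$, and put $b_j=(\sum_k\|x_{kj}\|_{(j)}^2)^{1/2}$.
Then $\sum_jw_j^2b_j^2=\sum_k\|x_k\|_w^2$.
Apply \eqref{eq:control} to the family $(x_{kj})_k$ for each $j$ and add the results.
This gives vectors $y_{hi}$ with
$$
\sum_ka_{hk}x_k=\sum_iy_{hi},\qquad\Big(\sum_h\|y_{hi}\|_{(i)}^q\Big)^{1/q}\leqslant(Eb)_i.
$$
By the definition of $\|\cdot\|_w$ and \eqref{eq:Mink},
$$
\Big(\sum_h\Big\|\sum_ka_{hk}x_k\Big\|_w^q\Big)^{2/q}\leqslant\sum_iw_i^2(Eb)_i^2.
$$
We finish with Schur's test. By the Cauchy--Schwarz inequality,
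$$(Eb)_i^2\leqslant(Eu)_i\sum_je_{ij}\frac{b_j^2}{u_j}\leqslant\alpha u_i\sum_je_{ij}\frac{b_j^2}{u_j}.$$
Therefore
$$
\sum_iw_i^2(Eb)_i^2\leqslant\alpha\sum_j(E^tv)_j\frac{b_j^2}{u_j}\leqslant\alpha^2\sum_jw_j^2b_j^2=\alpha^2\sum_k\|x_k\|_w^2,
$$
as required. \qed

\section{Norms on graphs of large girth}\label{s:graphs}

\subsection{The result}
Fix an integer $n\geqslant2$.
A \emph{profile} is a function $\psi:\{0,1,2,\dots\}\to\mathbb C$ with $\psi(k)=0$ for $k>n$.
We consider finite connected simple cubic graphs, with vertex set $V$ and path metric $d$.
The girth is the length of a shortest cycle.

\begin{theorem}\label{Th:graph}
There are a number $\alpha(q)$, independent of $n$, and a number $\gamma(n,q)>2n+2$ with the following property.
If the girth exceeds $\gamma(n,q)$, then $\mathbb C^V$ carries a norm $\|\cdot\|$ such that
\begin{enumerate}
\item $\kappa_q(\mathbb C^V,\|\cdot\|)\leqslant\alpha(q)$;
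\item $\|F\|_\infty\leqslant3\|F\|$ for all $F\in\mathbb C^V$;
\item $\|\psi(d(x,\cdot))\|\leqslant\|\psi\|_q$ for every vertex $x$ and every profile $\psi$.
\end{enumerate}
\end{theorem}

The point of (3) is that the bound ignores the exponential growth of spheres.

\subsection{Definitions}
Put
$$
\beta=\frac12\Big(\frac12+\frac1q\Big),\qquad\delta=\frac12\Big(\frac12-\frac1q\Big),\qquad D=3\cdot2^n.
$$
Then $\delta>0$, $\beta-\delta=1/q$ and $\beta+\delta=1/2$.
A ball of radius $n$ has at most $D$ vertices, and a ball of radius $2n$ has at most $D^2$.
Choose an integer $J\geqslant1$ with $D^{1/q}\leqslant2^{\delta J}$, and set
$$\gamma(n,q)=2^{2J+1}D^3.$$
For the rest of this section the girth exceeds $\gamma(n,q)$.
In particular, two vertices at distance at most $n$ are joined by a unique geodesic.

For $x\in V$ and a set $B\subset V\setminus\{x\}$ with $|B|\leqslant3$, define
$$R(x,B)=\{y\in V\mid d(x,y)\leqslant n\text{ and the geodesic from $x$ to $y$ avoids }B\}.$$
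A \emph{piece} is a function of the form
$$\psi(d(x,\cdot))\,1_{R(x,B)},$$
where $\psi$ is a profile.
We call $x$ its \emph{centre}, $R(x,B)$ its \emph{region}, and the elements of $\{x\}\cup B$ its \emph{knots}.
A piece is always considered together with such a representation.

For $0\leqslant j<J$, an \emph{atom of order $j$} is a sum of at most $2^j$ pieces whose regions are pairwise disjoint and whose profiles satisfy $\|\psi\|_q\leqslant1$.
The atoms of order $j$ form a compact balanced set containing the indicator of every vertex.
Their convex hull is therefore the unit ball of a norm $\|\cdot\|_{(j)}$ on $\mathbb C^V$.
The last norm is
$$\|F\|_{(J)}=(D2^J)^{-1/q}\|F\|_q.$$
Atoms are bounded by $1$ in modulus. Together with the choice of $J$, this gives
\begin{equation}\label{eq:sup}
\|F\|_\infty\leqslant\|F\|_{(j)}\quad(0\leqslant j<J),\qquad\|F\|_\infty\leqslant2^{\beta J}\|F\|_{(J)}.
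\end{equation}

\subsection{}
Here is the scheme of the proof.
Given a family of atoms with coefficients, we put a mass on their knots.
Pieces whose centres carry very little mass are absorbed by the norm $\|\cdot\|_{(J)}$.
The remaining pieces live on a set so small that it induces a forest.
We cut this forest into cells of smaller and smaller mass.
On a cell that contains none of its knots, an atom is a sum of radial functions centred at the two entrances of the cell, and this form is preserved by linear combinations.
Counting the cells gives a controlling matrix, to which Theorem~\ref{Th:sum} applies.

On a line, with indicators of intervals as pieces, this is closely related to the construction of Pisier and Xu \cite{PX87}, which is our model.
Subdividing by mass to exploit the gap between the exponents $2$ and $q$ is the idea of the Christ--Kiselev lemma \cite{CK01}.
The tree-like structure of small subsets of sparse graphs is a familiar tool in metric embedding theory; see \cite{CMM10}.

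\subsection{Auxiliary lemmas}

\begin{lemma}\label{l:sort}
Let $F$ be a sum of at most $M$ pieces with pairwise disjoint regions and profiles $\psi_s$.
Put $Q=(\sum_s\|\psi_s\|_q^q)^{1/q}$.
Then $F=F^{(0)}+\dots+F^{(J)}$, where $\|F^{(i)}\|_{(i)}\leqslant2^{-i/q}Q$ for all $i$, and $F^{(i)}=0$ whenever $2^i>M$.
\end{lemma}

The next lemma is a standard fact on separators in trees.

\begin{lemma}\label{l:forest}
Let $W$ be a finite forest, and let $\rho$ be a nonnegative measure of total mass at most $t$ on its vertices.
There are sets of vertices $Z_0\subset Z_1\subset\cdots$ with $|Z_\ell|\leqslant2^{\ell+2}t$ such that every component of $W\setminus Z_\ell$ has mass at most $2^{-\ell}$ and is joined to $Z_\ell$ by at most two edges.
\end{lemma}

These two lemmas serve to prove the main estimate.

\begin{lemma}\label{l:matrix}
Put $\Lambda=200/(1-2^{-2\delta})$.
The norms $\|\cdot\|_{(0)},\dots,\|\cdot\|_{(J)}$ are controlled by the matrix $E$ with entries
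$$
e_{ij}=\begin{cases}\Lambda\,2^{(j-i)/q},&\text{if $i\leqslant j$;}\\ \Lambda\,2^{(j-i)/2},&\text{if $i\geqslant j$.}\end{cases}
$$
\end{lemma}

The entries above the diagonal are exponentially large, so the norm of $E$ is unbounded as $n\to\infty$.
Its spectral radius stays bounded, because the entries below the diagonal decay at a faster rate.

\subsection{Proof of Theorem~\ref{Th:graph}}
The matrix of Lemma~\ref{l:matrix} can be written as $e_{ij}=\Lambda\,2^{\beta(j-i)}2^{-\delta|i-j|}$.
Hence the vectors $u_j=2^{-\beta j}$ and $v_j=2^{\beta j}$ satisfy $Eu\leqslant\alpha u$ and $E^tv\leqslant\alpha v$ with
$$\alpha=\alpha(q)=\Lambda\sum_{k\in\mathbb Z}2^{-\delta|k|}.$$
Let $\|\cdot\|=\|\cdot\|_w$ with $w_j=2^{\beta j}$.
Theorem~\ref{Th:sum} gives (1).

If $F=\sum_jF_j$, then \eqref{eq:sup} and the Cauchy--Schwarz inequality give
$$
\|F\|_\infty\leqslant\Big(1+\sum_{j<J}2^{-2\beta j}\Big)^{1/2}\Big(\sum_jw_j^2\|F_j\|_{(j)}^2\Big)^{1/2}.
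$$
The first factor is less than $3$ because $2\beta>1/2$. This proves (2).

Finally, $\psi(d(x,\cdot))$ is a piece with $B=\varnothing$.
It is an atom of order $0$ when $\|\psi\|_q\leqslant1$, and $w_0=1$. This proves (3). \qed

\subsection{Proof of Lemma~\ref{l:sort}}
Number the pieces by $s=1,2,\dots$ so that $\|\psi_s\|_q$ is nonincreasing.
Then $\|\psi_s\|_q\leqslant s^{-1/q}Q$.
For $i<J$ let $F^{(i)}$ be the sum of the pieces with $2^i\leqslant s<2^{i+1}$.
It equals $2^{-i/q}Q$ times an atom of order $i$.
Let $F^{(J)}$ be the sum of the pieces with $s\geqslant2^J$.
The regions are disjoint and have at most $D$ vertices each, so $\|F^{(J)}\|_q^q\leqslant DQ^q$.
This means that $\|F^{(J)}\|_{(J)}\leqslant2^{-J/q}Q$.
If $2^i>M$, the sum defining $F^{(i)}$ is empty. \qed

\subsection{Proof of Lemma~\ref{l:forest}}
Choose a root in each tree of $W$. We count every vertex among its own descendants.

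For each $\ell$ construct a set $U_\ell$ as follows, starting from the whole forest.
As long as there is a vertex whose remaining descendants have total mass greater than $2^{-\ell}$, take such a vertex of maximal depth, put it into $U_\ell$, and remove all its remaining descendants.
Each step removes mass greater than $2^{-\ell}$, so $|U_\ell|\leqslant2^\ell t$.

A component of $W\setminus U_\ell$ is either what is left of a tree at the end, or the set of descendants of a child of a chosen vertex that remained when this vertex was chosen.
In the first case its mass is at most $2^{-\ell}$ because the process has stopped.
In the second case the same bound follows from the maximality of the depth.

Put $U=U_0\cup\dots\cup U_\ell$.
Let $Z_\ell$ consist of $U$ and of all vertices that have at least two children with descendants in $U$.
The added vertices are the branch points of a rooted forest with at most $|U|$ leaves.
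Hence $|Z_\ell|\leqslant2|U|\leqslant2^{\ell+2}t$.
Clearly $U_\ell\subset Z_\ell\subset Z_{\ell+1}$, and the first inclusion gives the mass bound.

Let $C$ be a component of $W\setminus Z_\ell$.
At most one edge leaves $C$ towards the root.
Suppose that two edges leave $C$ away from the root, ending at $z,z'\in Z_\ell$.
Both $z$ and $z'$ have descendants in $U$.
The highest vertex of the path from $z$ to $z'$ lies in $C$ and has two children with descendants in $U$.
So it belongs to $Z_\ell$, a contradiction. \qed

\subsection{Proof of Lemma~\ref{l:matrix}}
Fix an admissible matrix $A$ and an index $j$. We must produce the decomposition \eqref{eq:control}.
If $j=J$, take $y_{hJ}=\sum_ka_{hk}x_k$ and $y_{hi}=0$ for $i<J$, and use \eqref{eq:lq}.
From now on $j<J$.

\medskip
\textbf{1. Reduction to atoms.}
Put $c_k=\|x_k\|_{(j)}$.
After discarding zero vectors and rescaling, we may assume that $c_k>0$ and $\sum_kc_k^2=1$.
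The family $(x_k)_k$ is a convex combination of families $(c_kF_k)_k$ in which every $F_k$ is an atom of order $j$.
The expression $(\sum_h\|y_{hi}\|_{(i)}^q)^{1/q}$ is a norm, so decompositions can be averaged.
It is therefore enough to find, for given atoms $F_k$ of order $j$, a decomposition
\begin{equation}\label{eq:goal}
\sum_ka_{hk}c_kF_k=\sum_{i=0}^Jy_{hi}\qquad\text{with}\qquad\Big(\sum_h\|y_{hi}\|_{(i)}^q\Big)^{1/q}\leqslant e_{ij}.
\end{equation}

Fix a representation of each $F_k$ as an atom, and let $K_k$ be the set of knots of its pieces.
Then $|K_k|\leqslant2^{j+2}$, so the measure
$$\rho(x)=\sum_kc_k^2\,1_{K_k}(x),\qquad x\in V,$$
has total mass at most $2^{j+2}$.
Call a vertex $x$ \emph{heavy} if $\rho(x)>2^{-J}/D$, and \emph{light} otherwise.
Write $F_k=F_k'+F_k''$, where $F_k'$ collects the pieces with heavy centres and $F_k''$ those with light centres.

\medskip
\textbf{2. The light pieces.}
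Put $\sigma(y)=\sum_kc_k^2|F_k''(y)|^2$.
We have $|F_k''|\leqslant1$, and $F_k''(y)\neq0$ only if $K_k$ contains a light vertex within distance $n$ of $y$.
So $\sigma(y)$ is at most the total mass of the light vertices within distance $n$ of $y$.
It follows that
$$\max_y\sigma(y)\leqslant2^{-J},\qquad\sum_y\sigma(y)\leqslant D2^{j+2}.$$
By the first inequality in \eqref{eq:lq},
$$
\sum_h\Big\|\sum_ka_{hk}c_kF_k''\Big\|_{(J)}^q\leqslant\frac{2^{-J(q/2-1)}D2^{j+2}}{D2^J}=4\cdot2^{j-Jq/2}\leqslant4\cdot2^{(j-J)q/2}.
$$
Thus
\begin{equation}\label{eq:light}
\Big(\sum_h\Big\|\sum_ka_{hk}c_kF_k''\Big\|_{(J)}^q\Big)^{1/q}\leqslant2\cdot2^{(j-J)/2}.
\end{equation}

\medskip
\textbf{3. The forest and its cells.}
There are at most $2^{j+2}\cdot2^JD\leqslant2^{2J+1}D$ heavy vertices.
Let $W$ be the subgraph induced on the vertices within distance $2n$ of a heavy vertex.
It has at most $2^{2J+1}D^3=\gamma(n,q)$ vertices, so it is a forest.
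All the functions $F_k'$ are supported in $W$.

Call a vertex $g$ \emph{inner} if it is within distance $n$ of a heavy vertex.
Every geodesic of length at most $n$ starting from an inner vertex lies in $W$.
Let $d_W\geqslant d$ be the path metric of $W$.
If $g$ is inner and $y$ lies in the same tree of $W$, then $d(g,y)$ and $d_W(g,y)$ are either equal or both greater than $n$. Hence
\begin{equation}\label{eq:metrics}
\psi(d(g,y))=\psi(d_W(g,y))\quad\text{for every profile }\psi.
\end{equation}

Apply Lemma~\ref{l:forest} to $W$ and the restriction of $\rho$, with $t=2^{j+2}$.
The \emph{cells of level $\ell$} are the singletons $\{z\}$, $z\in Z_\ell$, and the components of $W\setminus Z_\ell$.
They partition $W$.
We regard cells of different levels as different objects.
Each cell of level $\ell\geqslant1$ lies in a unique cell of level $\ell-1$, its \emph{parent}.

A \emph{gate of level $\ell$} is an inner vertex that belongs to $Z_\ell$ or has a neighbour in $Z_\ell$.
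Each cell of level $\ell$ contains at most two gates of that level; we call them its gates.
Since the graph is cubic,
\begin{equation}\label{eq:gates}
\text{the number of gates of level $\ell$ is at most }4|Z_\ell|\leqslant2^{j+\ell+6}.
\end{equation}

For a cell $C$ let $\partial C$ be the set of vertices of $W\setminus C$ adjacent to $C$. Then $|\partial C|\leqslant3$.
Let $g$ be a gate of $C$.
A geodesic of length at most $n$ starting from $g$ is a path in the forest $W$, so it avoids $\partial C$ exactly when it ends in $C$.
Thus $R(g,\partial C)=\{y\in C\mid d(g,y)\leqslant n\}$.
Consequently, for every profile $\psi$, the function $\psi(d(g,\cdot))1_C$ is a piece whose region is contained in $C$.

\medskip
\textbf{4. Atoms on clean cells.}
Call a cell $C$ of level $\ell$ \emph{clean for $k$} if either $C=\{z\}$ with $z\in Z_\ell$, or $C\cap K_k=\varnothing$.
We claim that in this case
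\begin{equation}\label{eq:clean}
F_k'1_C=\sum_{g\text{ a gate of }C}\psi_{k,C,g}(d(g,\cdot))\,1_C,
\end{equation}
where the $\psi_{k,C,g}$ are profiles with $\|\psi_{k,C,g}\|_q\leqslant1$.

First let $C=\{z\}$ with $z\in Z_\ell$.
If $z$ is not inner, then $F_k'(z)=0$.
If $z$ is inner, it is a gate, and we take the profile equal to $F_k'(z)$ at $0$ and to zero elsewhere.

Now let $C$ be a component of $W\setminus Z_\ell$ with $C\cap K_k=\varnothing$.
Consider a piece $\psi(d(x,\cdot))1_{R(x,B)}$ of $F_k'$ whose region meets $C$.
Its centre $x$ is heavy, lies outside $C$, and belongs to the same tree of $W$ as $C$.
Let $g$ be the vertex of $C$ nearest to $x$ in this tree.
The path in $W$ from $x$ to any $y\in C$ consists of the path from $x$ to $g$ followed by a path inside $C$.

Since the region meets $C$, it contains $g$. In particular $g$ is inner.
The vertex preceding $g$ on the path from $x$ belongs to $Z_\ell$, so $g$ is a gate of $C$.
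Since $g\in R(x,B)$ and $B\cap C=\varnothing$, the path from $x$ to every $y\in C$ avoids $B$.
By \eqref{eq:metrics}, applied to $x$ and to $g$, the value of the piece at $y\in C$ is
$$\psi\big(d(x,g)+d_W(g,y)\big)=\widetilde\psi(d(g,y)),\qquad\text{where }\ \widetilde\psi=\psi(d(x,g)+\cdot\,).$$
Here $\widetilde\psi$ is a profile and $\|\widetilde\psi\|_q\leqslant\|\psi\|_q\leqslant1$.
Different pieces of $F_k'$ lead to different gates, because their regions are disjoint.
Assigning the zero profile to the unused gates, we obtain \eqref{eq:clean}.

\medskip
\textbf{5. Decomposition by levels.}
If the parent of a cell is clean for $k$, so is the cell.
If $2^{-\ell}<c_k^2$, then every cell of level $\ell$ is clean for $k$, because a component meeting $K_k$ has mass at least $c_k^2$.

Let $I(C)$ be the set of those $k$ for which $C$ is clean while its parent, if there is one, is not.
For each fixed $k$, the cells $C$ of all levels with $k\in I(C)$ form a partition of $W$.
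Moreover, for a cell $C$ of level $\ell$,
\begin{equation}\label{eq:mass}
\sum_{k\in I(C)}c_k^2\leqslant2^{1-\ell}.
\end{equation}
This is clear if $\ell=0$ or $I(C)$ is empty.
Otherwise the parent of $C$ is a component of $W\setminus Z_{\ell-1}$ that meets $K_k$ for every $k\in I(C)$, and its mass is at most $2^{1-\ell}$.

For a gate $g$ of a cell $C$ define the profile
$$\Psi_{h,C,g}=\sum_{k\in I(C)}a_{hk}c_k\psi_{k,C,g}.$$
By \eqref{eq:clean},
$$
\sum_ka_{hk}c_kF_k'=\sum_{\ell\geqslant0}H_{h\ell},\qquad H_{h\ell}=\sum_{C,g}\Psi_{h,C,g}(d(g,\cdot))\,1_C,
$$
where the last sum runs over the cells of level $\ell$ and their gates.
Only finitely many levels contribute.
With the same range of summation, put $Q_{h\ell}=(\sum_{C,g}\|\Psi_{h,C,g}\|_q^q)^{1/q}$.
Inequalities \eqref{eq:lq} and \eqref{eq:mass} give $\sum_h\|\Psi_{h,C,g}\|_q^q\leqslant2^{(1-\ell)q/2}$.
Combining this with \eqref{eq:gates}, we get
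\begin{equation}\label{eq:Q}
\Big(\sum_hQ_{h\ell}^q\Big)^{1/q}\leqslant2^{(j+\ell+6)/q}\,2^{(1-\ell)/2}\leqslant12\cdot2^{j/q}\,2^{-2\delta\ell}.
\end{equation}

\medskip
\textbf{6. Conclusion.}
A cell has at most two gates.
So $H_{h\ell}$ is a sum of two functions, each of which is a sum of at most $2^{j+\ell+6}$ pieces with disjoint regions.
Applying Lemma~\ref{l:sort} to both, we obtain $H_{h\ell}=\sum_{i=0}^JH_{h\ell}^{(i)}$, where
$$\|H_{h\ell}^{(i)}\|_{(i)}\leqslant2\cdot2^{-i/q}Q_{h\ell},\qquad H_{h\ell}^{(i)}=0\ \text{ if }\ \ell<i-j-6.$$
Put $y_{hi}'=\sum_\ell H_{h\ell}^{(i)}$.
By \eqref{eq:Q} and the inequality $2^{12\delta}\leqslant8$,
\begin{align*}
\Big(\sum_h\|y_{hi}'\|_{(i)}^q\Big)^{1/q}
&\leqslant24\cdot2^{(j-i)/q}\sum_{\ell\geqslant\max(0,\,i-j-6)}2^{-2\delta\ell}\\
&\leqslant\frac{192}{1-2^{-2\delta}}\,2^{(j-i)/q}\,2^{-2\delta\max(0,\,i-j)}=\frac{192}{200}\,e_{ij}.
\end{align*}
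The last equality holds because $1/q+2\delta=1/2$.
Finally, let $y_{hi}=y_{hi}'$ for $i<J$, and let
$$y_{hJ}=y_{hJ}'+\sum_ka_{hk}c_kF_k''.$$
By \eqref{eq:light}, the added term contributes at most $\frac2{200}e_{Jj}$.
This proves \eqref{eq:goal}. \qed

\section{Construction of the semigroup}\label{s:semigroup}

\subsection{Definitions}
The group $\Gamma=\langle s_1,s_2,s_3\mid s_1^2=s_2^2=s_3^2=1\rangle$ is virtually free, hence residually finite.
For each $n\geqslant2$ choose a finite quotient $G_n$ of $\Gamma$ in which no nonempty reduced word of length at most $\gamma(n,q)$ is trivial.
The Cayley graph of $G_n$, with edges $\{x,xs_i\}$, is a connected simple cubic graph of girth greater than $\gamma(n,q)$.
Let $X_n$ be the space $\mathbb C^{G_n}$ with the norm of Theorem~\ref{Th:graph}, and put
$$X=\Big(\bigoplus_{n\geqslant2}X_n\Big)_{\ell^2},\qquad G=\prod_{n\geqslant2}G_n.$$
As an $\ell^2$-sum of finite dimensional spaces, $X$ is separable and reflexive.
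By (a) and (b) of Subsection~\ref{ss:kappa}, it has type $2$ and cotype $q$.
We equip the compact group $G$ with its Haar probability measure.

Let $\nu_n$ be the uniform measure on the three generators of $G_n$. Define
$$
\mu_t=\bigotimes_{n\geqslant2}\Big(e^{-t\sqrt n}\sum_{k=0}^\infty\frac{(t\sqrt n)^k}{k!}\,\nu_n^{*k}\Big),\qquad
T_tf(x)=\int_Gf(xy)\,d\mu_t(y).
$$
The $\mu_t$ are symmetric probability measures with $\mu_s*\mu_t=\mu_{s+t}$.
Functions of finitely many coordinates are dense in $L^p(G)$ and in $L^p(G;X)$ for $p<\infty$, which gives strong continuity on these spaces.
Hence $(T_t)$ is a symmetric diffusion semigroup.

Let $L$ be the generator of $(T_t^X)$ on $L^p(G;X)$.
A function $f:G_n\to X$, regarded as a function on $G$, lies in the domain of $L$, and
\begin{equation}\label{eq:gen}
Lf=\sqrt n\,(M_nf-f),\qquad\text{where }\ M_nf(x)=\frac13\sum_{i=1}^3f(xs_i).
\end{equation}

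\subsection{Proof of Theorem~\ref{Th:main}}
We verify the hypothesis of observation (2) in Subsection~\ref{ss:obs}.
The approximate eigenvectors are truncated spherical functions of the cubic tree; see \cite{FP83} for background.
The eigenvalues of the bounded spherical functions fill an ellipse that has a vertical tangent at $1$.
The factor $\sqrt n$ in \eqref{eq:gen} magnifies the part of this ellipse near $1$ into a half-plane.

Fix $\zeta$ with $\operatorname{Re}\zeta<0$. For large $n$ put
$$
z_n=e^{3\zeta/\sqrt n},\qquad\lambda_n=\frac{2z_n+z_n^{-1}}3,\qquad b_n=\frac{4z_n^2-1}{6z_n^2-3},
$$
$$\varphi_n(k)=b_nz_n^k+(1-b_n)(2z_n)^{-k},\qquad k\geqslant0.$$
The numbers $z_n$ and $(2z_n)^{-1}$ are the roots of $2\xi^2-3\lambda_n\xi+1=0$.
Together with the choice of $b_n$, this gives
\begin{equation}\label{eq:rec}
\varphi_n(0)=1,\quad\varphi_n(1)=\lambda_n,\quad\tfrac23\varphi_n(k+1)+\tfrac13\varphi_n(k-1)=\lambda_n\varphi_n(k)\quad(k\geqslant1).
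\end{equation}
As $n\to\infty$ we have $z_n\to1$, $b_n\to1$ and $\lambda_n=1+\zeta/\sqrt n+O(1/n)$.
Also $|z_n|^n=e^{3\sqrt n\operatorname{Re}\zeta}$. Therefore
\begin{equation}\label{eq:limits}
\sqrt n\,(\lambda_n-1)\to\zeta,\qquad\sqrt n\,\big(|\varphi_n(n-1)|+|\varphi_n(n)|\big)\to0.
\end{equation}

Let $\psi_n(k)=\varphi_n(k)$ for $k<n$ and $\psi_n(k)=0$ for $k\geqslant n$.
Define $f_n:G_n\to X_n\subset X$ by
$$f_n(x)=\psi_n(d(x,\cdot)).$$
Since $\psi_n(0)=1$, Theorem~\ref{Th:graph}(2) gives $\|f_n(x)\|\geqslant1/3$ for all $x$.

We compute $M_nf_n(x)$ at a vertex $y$ with $d(x,y)=k$.
If $k=0$, all three neighbours of $x$ are at distance $1$ from $y$.
If $1\leqslant k\leqslant n$, one of them is at distance $k-1$ and two are at distance $k+1$, because the girth exceeds $2n+2$.
If $k>n$, all of them are at distance at least $n$.
By \eqref{eq:rec}, it follows that
$$M_nf_n(x)-\lambda_nf_n(x)=\theta_n(d(x,\cdot)),$$
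where $\theta_n(n-1)=-\frac23\varphi_n(n)$, $\theta_n(n)=\frac13\varphi_n(n-1)$, and $\theta_n$ vanishes elsewhere.
Theorem~\ref{Th:graph}(3) now yields
$$\|M_nf_n(x)-\lambda_nf_n(x)\|\leqslant|\varphi_n(n-1)|+|\varphi_n(n)|\qquad\text{for all }x\in G_n.$$
Taking norms in $L^p(G;X)$ and using \eqref{eq:gen} and \eqref{eq:limits}, we obtain
$$
\frac{\|Lf_n-\zeta f_n\|}{\|f_n\|}\leqslant3\sqrt n\,\big(|\varphi_n(n-1)|+|\varphi_n(n)|\big)+\big|\sqrt n\,(\lambda_n-1)-\zeta\big|\to0.
$$
Both observations of Subsection~\ref{ss:obs} now apply, and the theorem follows. \qed

\subsection{Proof of Theorem~\ref{Th:two}}
Let $x,y$ be independent random elements of $G$, distributed according to the Haar measure and to $\mu_1$.
Equip $\Omega=G\times G$ with the law of $(\omega_1,\omega_2)=(x,xy)$.
Both marginals are the Haar measure.
Since $\mu_1$ is symmetric, the law is invariant under exchanging the coordinates.

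Let $P_i$ be the conditional expectation given $\omega_i$.
For $f\in L^p(G;X)$ we have
$$P_1\big(f(\omega_2)\big)=(T_1^Xf)(\omega_1),\qquad P_2\big(f(\omega_1)\big)=(T_1^Xf)(\omega_2).$$
So the functions of $\omega_1$ form an isometric copy of $L^p(G;X)$ on which $P_1P_2$ acts as $T_2^X$.
By Theorem~\ref{Th:main},
$$\|(P_1P_2)^{N+1}-(P_1P_2)^N\|\geqslant\|T_{2N+2}^X-T_{2N}^X\|=2.$$
The reverse inequality holds because $P_1$ and $P_2$ are contractions. \qed

\end{document}
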